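\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Qu}[Thm]{Question}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\lk}{lk}
\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Expander manifolds in every degree and the first eigenvalue on 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed orientable manifold of dimension at least 3 has metrics of volume 1 for which the first positive eigenvalue of the Hodge Laplacian is arbitrarily large in all degrees at once. This settles the remaining case, that of 1-forms, of a question of Berger and Tanno. In contrast, we show that a 3-sphere of volume 1 whose loops have fillings of small area can be cut by a small surface, answering a question of Papasoglu and Swenson. We prove also that a lower Ricci bound implies continuity of the isoperimetric profile, answering a question of Nardulli and Pansu.
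\end{abstract}
\maketitle

\section{Introduction}

An expander graph may be described either as a graph that is hard to cut or as a graph with a spectral gap. Both descriptions make sense for Riemannian manifolds. Papasoglu and Swenson \cite{PS} use the first. They call a sequence $M_j$ of closed manifolds of volume 1 an \textit{expander sequence} if every hypersurface cutting $M_j$ into two parts of volume at least $1/j$ has area at least $j$. They construct such sequences of 3-spheres (see also \cite{BI}) and ask whether this remains possible when loops are required to have small fillings. We start from the second description, in which cutting and filling are measured by the same operator.

\begin{Def}
For a closed connected Riemannian manifold $M$ let $\lambda_{1,p}(M)$ be the smallest positive eigenvalue of the Hodge Laplacian on $p$-forms. A sequence $M_j$ of such manifolds, all of volume 1, is an \textit{expander in degree $p$} if $\lambda_{1,p}(M_j)\to\infty$.
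\end{Def}

The basic problem is to decide whether there are such sequences on a fixed manifold $M^n$. On a closed orientable surface there are none, by the theorems of Hersch \cite{He} and Yang--Yau \cite{YY}. Berger \cite{Be} asked whether this persists for functions in higher dimensions. Urakawa \cite{Ur} showed that it fails on $S^3$, and Colbois--Dodziuk \cite{CD} that it fails on every closed manifold of dimension $n\geq3$.

Tanno \cite{Ta} raised the same question for forms. Gentile and Pagliara \cite{GP} constructed expanders in degree $p$ for $n\geq4$ and $2\leq p\leq n-2$. As far as we know the case $p=1$ has remained open in all dimensions $n\geq 3$ (see e.g.\ \cite{AT}). The positive spectrum on 1-forms consists of the positive spectrum on functions and the spectrum on coexact 1-forms. Each part can be made large separately (\cite{CD}, \cite{Gu}), and the difficulty is to do both at once. For a natural class of 3-dimensional metrics Gentile \cite{Ge} proved that this is impossible.

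Zung \cite{Zu} constructed rational homology 3-spheres of bounded geometry and unbounded volume with a uniform spectral gap in all degrees. The topology of these manifolds varies. Indeed he showed that if expansion is measured by the volumes of fillings, then expansion in all dimensions forces large torsion in homology.

We show that for the spectrum there is no such obstruction. We write $h(M)$ for the Cheeger constant.

\begin{Thm}\label{main}
For each $n\geq3$ there is $c_n>0$ with the following property. Let $M$ be a closed connected orientable $n$-manifold and let $V>0$. Then $M$ has a smooth Riemannian metric with
$$\vol(M)\geq V,\qquad h(M)\geq c_n,\qquad \lambda_{1,p}(M)\geq c_n\quad\text{for all } 0\leq p\leq n.$$
If $M$ is not orientable the same holds for $0\leq p\leq n-2$.
\end{Thm}

After rescaling to volume 1, every closed orientable manifold of dimension at least 3 carries an expander sequence which is also an expander in every degree. In particular $\lambda_{1,1}\vol^{2/n}$ is unbounded on every closed manifold of dimension at least 3.

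The main case is $n=3$, which we treat in section 3. As in \cite{Bu} and \cite{PS} we begin with a surface $\Sigma$ modelled on an expander graph with $N$ vertices. We embed the slab $\Sigma\times[0,t]$ in $M$ and make the rest of $M$ very small, so the volume is about $Nt$. We show that the coexact 1-forms have a uniform gap as long as $t\|A\|$ stays bounded, where $A$ is the symmetrized Seifert matrix of $\Sigma$. A bound $\|A\|\leq N$ would allow only bounded volume. However we are free to decide how the bands of $\Sigma$ cross each other, and random crossings give $\|A\|\leq4\sqrt N$. The volume can then be as large as $\sqrt N$. Higher dimensions follow by induction in section 4.

In dimension 3 an exact 2-form is a diffuse 1-cycle and a primitive is a diffuse filling of it. So Theorem \ref{main} gives expander sequences of 3-spheres in which 1-cycles have very small fillings in the $L^2$ sense. The situation is the opposite when fillings are measured by area. We show in section 5 that such 3-spheres are then easy to cut, which answers Question 4.1 of \cite{PS}. Glynn-Adey and Zhu \cite{GAZ} had proved this under an additional bound on the diameter. In section 6 we settle the problem of Nardulli and Pansu \cite{NP} on the isoperimetric profile, recalled at the end of \cite{PS}.

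\section{Shrinking the complement of a domain}

We write $\|\cdot\|$ for the $L^2$ norm of a form. Let $X$ be a compact Riemannian manifold, possibly with boundary. We denote by $P_p(X)$ the least number such that every exact $(p+1)$-form $\beta$ has a primitive $\theta$ with $\|\theta\|\leq P_p(X)\|\beta\|$. We denote by $Q(X)$ the least number such that
$$\inf_{a\in\R}\int_X|u-a|\leq Q(X)\int_X|du|$$
for all smooth functions $u$.

Let $M^n$ be closed and connected. The primitive of least norm is the coexact one, so $P_p(M)^{-2}$ is the first eigenvalue on coexact $p$-forms, and also on exact $(p+1)$-forms (see \cite{Do}). Hence
\begin{equation}\label{hodge}
\lambda_{1,p}(M)=\min\big(P_{p-1}(M)^{-2},\,P_p(M)^{-2}\big),
\end{equation}
where terms with index $-1$ or $n$ are omitted. If $M$ is orientable the Hodge star gives $P_p(M)=P_{n-1-p}(M)$. We have also $Q(M)=1/h(M)$, and Cheeger's inequality \cite{Ch} says that $P_0(M)\leq2Q(M)$.

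When $n=3$ and $M$ is oriented there is another description of $P_1$. For exact 2-forms $\beta=d\alpha$ and $\beta'$ set
$$\Hel(\beta,\beta')=\int_M\alpha\wedge\beta',\qquad \Hel(\beta)=\Hel(\beta,\beta).$$
This is the \textit{helicity} (see \cite{AK}, ch.\ III). By Stokes' theorem it is symmetric and independent of $\alpha$. It does not depend on the metric. Let $\alpha_i$ be an orthonormal basis of coexact 1-forms with $*d\alpha_i=\nu_i\alpha_i$. The numbers $\nu_i^2$ are the eigenvalues of the Laplacian on these forms, and $\Hel(\sum b_i{*\alpha_i})=\sum b_i^2/\nu_i$. Therefore
\begin{equation}\label{hel}
P_1(M)=\sup\big\{|\Hel(\beta)|:\ \beta\text{ exact},\ \|\beta\|=1\big\}.
\end{equation}

We explain now how to concentrate a metric $g$ on $M^n$, $n\geq3$, near a compact domain $U\subset M$. This device is due to Colin de Verdi\`ere \cite{CdV} for functions and was extended to forms by Jammes \cite{Ja}. We prove the one-sided estimates that we need.

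Given $0<\epsilon<1$ and $\delta>0$, take a smooth function $\rho:M\to[\epsilon,1]$ equal to 1 on $U$ and to $\epsilon$ outside the $\delta$-neighbourhood $U_\delta$ of $U$. Set $g'=\rho^2g$. Clearly $\vol(M,g')\geq\vol(U,g)$, and for a $q$-form $\omega$
$$\|\omega\|_{g'}^2=\int_M\rho^{\,n-2q}|\omega|^2.$$
Here and in the next lemma, norms and integrals refer to $g$ unless marked otherwise.

\begin{Lem}\label{shrink}
The following hold if $\epsilon$ is small enough and $\delta$ is small enough in terms of $\epsilon$.
\begin{itemize}
\item[(a)] If $U$ is connected then $Q(M,g')\leq Q(U)+1$.
\item[(b)] If $\bd U$ is smooth, $0<p<n/2$ and $H^p(U;\R)=0$, then $P_p(M,g')\leq P_p(U)+1$.
\item[(c)] Suppose that $n=3$, $M$ is oriented, and $|\Hel(\beta)|\leq B\|\beta\|^2$ for all exact $L^2$ 2-forms $\beta$ vanishing outside $U$. Then $P_1(M,g')\leq B+1$.
\end{itemize}
\end{Lem}

\begin{proof}
Set $\eta=\vol(U_\delta\setminus U)$, which tends to 0 with $\delta$. The constants $C$ below depend on $(M,g)$ and $U$, but not on $\epsilon$, $\delta$ or $\rho$.

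(a) Let $\bar u$ be the mean of $u$ on $M$ and let $a$ minimize $\int_U|u-a|$. Then $\vol(U)|a-\bar u|\leq2\int_U|u-\bar u|$. So the Sobolev--Poincar\'e inequality bounds the $L^{n/(n-1)}(M)$ norm of $u-a$ by $C\int_M|du|$. By H\"older's inequality
$$\int_{M\setminus U}\rho^n|u-a|\leq C(\epsilon^n+\eta^{1/n})\int_M|du|\leq C(\epsilon+\eta^{1/n}\epsilon^{1-n})\int_M\rho^{n-1}|du|.$$
The last integral is the $L^1$ norm of $du$ for $g'$, and the factor in front of it can be made less than 1. Adding $\int_U|u-a|\leq Q(U)\int_U|du|$ gives (a).

(b) We use the following standard fact (\cite{Sc}, ch.\ 3). On a compact manifold with smooth, possibly empty, boundary, the primitive of least $L^2$ norm of an exact form $\omega$ has $W^{k+1,2}$ norm at most $C\|\omega\|_{W^{k,2}}$.

Let $\beta$ be an exact $(p+1)$-form on $M$, and let $\theta_0,\theta_1$ be its primitives of least norm on $M$ and on $U$ respectively. The form $\theta_1-\theta_0$ is closed on $U$. So it equals $d\tau$ for some $\tau$ with $\|\tau\|_{W^{2,2}(U)}\leq C\|\beta\|$. Extend $\tau$ to $M$ with a bound of the same kind and set $\theta=\theta_0+d\tau$. This is a primitive of $\beta$ which equals $\theta_1$ on $U$, and $\|\theta\|_{W^{1,2}(M)}\leq C\|\beta\|$. By the Sobolev and H\"older inequalities
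$$\int_{M\setminus U}\rho^{\,n-2p}|\theta|^2\leq C(\epsilon^{n-2p}+\eta^{2/n})\|\beta\|^2.$$
On the other hand $\|\beta\|^2\leq\max(1,\epsilon^{2p+2-n})\|\beta\|_{g'}^2$. Since $n-2p\geq1$, the integral above is at most $C(\epsilon+\eta^{2/n}\epsilon^{-n})\|\beta\|_{g'}^2$, and again the factor can be made less than 1. It follows that $\|\theta\|_{g'}^2\leq(P_p(U)^2+1)\|\beta\|_{g'}^2$.

(c) We show that this holds whenever $\epsilon$ and $\delta$ are both small. Otherwise by \eqref{hel} there are $\epsilon_j,\delta_j\to0$, corresponding functions $\rho_j$, and exact 2-forms $\beta_j$ with
$$\int_M\rho_j^{-1}|\beta_j|^2=1,\qquad|\Hel(\beta_j)|>B+1.$$
Then $\|\beta_j\|\leq1$, and the integral of $|\beta_j|^2$ outside $U_{\delta_j}$ is at most $\epsilon_j$. So a subsequence converges weakly to an exact $L^2$ form $\beta$ which vanishes outside $U$ and has $\|\beta\|\leq1$. The coexact primitives of the $\beta_j$ for the metric $g$ are bounded in $W^{1,2}$, so along this subsequence they converge strongly in $L^2$. Hence $\Hel(\beta_j)\to\Hel(\beta)$, which contradicts $|\Hel(\beta)|\leq B$.
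\end{proof}

We will also need the behaviour of $Q$ and $P_p$ under products with an interval.

\begin{Lem}\label{product}
We have $Q(X\times[0,t])\leq Q(X)+t$. If $X$ is closed and $p<\dim X$ then $P_p(X\times[0,1])\leq P_p(X)+1$.
\end{Lem}

\begin{proof}
Let $z$ be the coordinate on the interval and let $\bar u$ be the average of $u$ over $z$. Then $\int|u-\bar u|\leq t\int|\bd_zu|$. Applying the definition of $Q(X)$ to $\bar u$ gives the first inequality.

For the second write an exact form as $\beta=\beta_1(z)+dz\wedge\beta_2(z)$, where $\beta_1(z),\beta_2(z)$ are forms on $X$. Choose $z_0$ with $\|\beta_1(z_0)\|\leq\|\beta\|$. The form $\beta_1(z_0)$ is exact, so it has a primitive $\theta$ with $\|\theta\|\leq P_p(X)\|\beta\|$. Since $\bd_z\beta_1=d_X\beta_2$, the form $\theta+\int_{z_0}^z\beta_2(s)\,ds$ is a primitive of $\beta$. Its norm is at most $(P_p(X)+1)\|\beta\|$.
\end{proof}

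\section{A sphere with no small eigenvalues}

By Pinsker's theorem \cite{Pi} there are $c>0$ and arbitrarily large 3-regular graphs in which every set $S$ of at most half the vertices is joined to its complement by at least $c|S|$ edges. Let $\Gamma$ be such a graph, with $N$ vertices.

We fix a disc $Y$ in the Euclidean plane in the shape of the letter Y. Its three arms end in disjoint unit squares, and its boundary is smooth except for the corners at the tips of the arms. We take a copy $Y_v$ for each vertex $v$ of $\Gamma$. For each edge $vw$ we glue the tip of an arm of $Y_v$ to the tip of an arm of $Y_w$, by an isometry compatible with the orientations. The result is a compact oriented flat surface $\Sigma$ with smooth boundary and area $N\area(Y)$.

\begin{Lem}\label{surface}
$Q(\Sigma)\leq C_0$, where $C_0$ does not depend on $N$.
\end{Lem}

\begin{proof}
Let $u_v$ be the mean of $u$ on $Y_v$. For adjacent $v,w$ the Poincar\'e inequalities on $Y_v$ and on $Y_v\cup Y_w$ give
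$$\int_{Y_v}|u-u_v|\leq C\int_{Y_v}|du|,\qquad|u_v-u_w|\leq C\int_{Y_v\cup Y_w}|du|,$$
with $C$ depending only on $Y$. Let $a$ be a median of the numbers $u_v$. We apply the expander property to the sets $\{v:u_v>s\}$ for $s>a$ and $\{v:u_v<s\}$ for $s<a$, and integrate over $s$. This gives
$$c\sum_v|u_v-a|\leq\sum_{\text{edges }vw}|u_v-u_w|.$$
The lemma follows from these three inequalities.
\end{proof}

We choose now an embedding of $\Sigma$ in $\R^3$. It is only a smooth embedding and has no relation to the metric of $\Sigma$.

Fix a spanning tree of $\Gamma$. There are $m=N/2+1\leq N$ edges outside the tree. For each of them pick one of the two unit squares that were glued along that edge, and call these squares $R_1,\dots,R_m$. Then $\Sigma$ is a disc with the $m$ bands $R_i$ attached. Let $a_i$ be an oriented loop that runs once along $R_i$ and otherwise stays in the disc. The classes of these loops form a basis of $H_1(\Sigma;\Z)$.

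Given an embedding of $\Sigma$ and a class $x\in H_1(\Sigma;\R)$, we denote by $x^+$ the class obtained by pushing $x$ off $\Sigma$ in the positive normal direction. The linking number $\lk(x,y^+)$ is the Seifert form of the embedding.

\begin{Lem}\label{seifert}
There is a smooth embedding of $\Sigma$ in $\R^3$ such that
$$|\lk(x,x^+)|\leq4\sqrt N\,\sum_{i=1}^m x_i^2\qquad\text{for all }x=\sum_{i=1}^m x_ia_i\in H_1(\Sigma;\R).$$
\end{Lem}

\begin{proof}
Start with any embedding and set $L_{ij}=\lk(a_i,a_j^+)$. Then $\lk(x,x^+)=x^TAx$, where $A=\frac12(L+L^T)$. The diagonal entries of $A$ are integers and the others are integers or half-integers.

We use the two moves by which one realizes a given Seifert matrix (see \cite{BZ}, ch.\ 8). Inserting a full twist in the band $R_i$ changes $L_{ii}$ by $\pm1$. Passing $R_i$ once through $R_j$, $j\neq i$, changes both $L_{ij}$ and $L_{ji}$ by the same amount $\pm1$. In each case either sign can be obtained, the other entries stay the same, and the result is a new embedding of the same surface. So we may add to $A$ any symmetric integer matrix.

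In this way we make all the integer entries of $A$ equal to 0, and we make each of the remaining entries $A_{ij}=A_{ji}$ equal to $\frac12$ or $-\frac12$, as we please. We choose these signs independently and uniformly at random. For a unit vector $x$ we have $x^TAx=\sum_{i<j}2A_{ij}x_ix_j$ and $\sum_{i<j}x_i^2x_j^2\leq\frac12$. By Hoeffding's inequality the probability that $|x^TAx|\geq2\sqrt m$ is at most $2e^{-4m}$.

The unit sphere of $\R^m$ has a $\frac14$-net with at most $9^m$ points, and the operator norm of a symmetric matrix $A$ is at most twice the maximum of $|x^TAx|$ over such a net (\cite{Ve}, ch.\ 4). Since $2\cdot9^me^{-4m}<1$, some choice of signs gives $\|A\|\leq4\sqrt m$.
\end{proof}

Let $M$ be a closed connected oriented 3-manifold. We identify an open ball in $M$ with $\R^3$ and embed $\Sigma$ in it as in Lemma \ref{seifert}. For $t>0$ we identify a closed collar on the positive side of $\Sigma$ with
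$$H=\Sigma\times[0,t].$$
Let $g$ be a smooth metric on $M$ whose restriction to $H$ is the product metric.

The interpretation of helicity as an average linking number is classical (see \cite{AK}). On the slab $H$ it gives the following estimate.

\begin{Prop}\label{slab}
Every exact $L^2$ 2-form $\beta$ on $M$ that vanishes outside $H$ satisfies
$$|\Hel(\beta)|\leq10\,t\sqrt N\,\|\beta\|^2.$$
\end{Prop}

\begin{proof}
We may assume that $\beta$ is smooth with compact support in the interior of $H$. Indeed we can push $\beta$ forward for a short time by a vector field pointing into $H$ along $\bd H$, and then convolve it in $\R^3$ with a small bump function. The resulting forms are closed and converge to $\beta$ in $L^2$. They are exact since $H^2_c(\R^3)=0$, and $\Hel$ is continuous in $L^2$.

Write $\beta=\beta_1(z)+dz\wedge\beta_2(z)$, where $z\in[0,t]$ and $\beta_1(z),\beta_2(z)$ are forms on $\Sigma$. Since $\beta$ is closed, $\bd_z\beta_1=d_\Sigma\beta_2$. It follows that
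$$\gamma=\int_0^t\beta_2(z)\,dz$$
is a closed 1-form with compact support in the interior of $\Sigma$. By the Cauchy--Schwarz inequality
\begin{equation}\label{gamma}
\|\gamma\|_{L^2(\Sigma)}^2\leq t\|\beta\|^2.
\end{equation}

Choose a smooth function $\chi$ with compact support in $(0,t/2)$ such that $0\leq\chi\leq4/t$ and $\int\chi=1$. Set
$$\beta_0=\chi(z)\,dz\wedge\gamma,\qquad\alpha(z)=\int_0^z\big(\beta_2(s)-\chi(s)\gamma\big)\,ds.$$
Both forms have compact support in the interior of $H$, and $\beta=\beta_0+d\alpha$. By \eqref{gamma} we have $\|\beta_0\|\leq2\|\beta\|$. Also $|\alpha|\leq2\int_0^t|\beta_2|\,dz$ pointwise, so $\|\alpha\|\leq2t\|\beta\|$. By the symmetry of $\Hel$,
\begin{equation}\label{error}
|\Hel(\beta)-\Hel(\beta_0)|=\Big|\int_H\alpha\wedge(\beta+\beta_0)\Big|\leq6t\|\beta\|^2.
\end{equation}

Let $x=\sum x_ia_i\in H_1(\Sigma;\R)$ be the Poincar\'e dual of $\gamma$. We claim that
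$$|\Hel(\beta_0)|=|\lk(x,x^+)|.$$
To see this let $\tilde\chi(z)=\chi(z-t/2)$ and $\tilde\beta_0=\tilde\chi(z)\,dz\wedge\gamma$. Then $\beta_0-\tilde\beta_0=d(\phi\gamma)$, where $\phi(z)=\int_0^z(\chi-\tilde\chi)$. As $\gamma\wedge\gamma=0$ we have $\phi\gamma\wedge\beta_0=0$. Hence $\Hel(\beta_0)=\Hel(\beta_0,\tilde\beta_0)$.

The forms $\beta_0$ and $\tilde\beta_0$ are supported in the disjoint slabs $\Sigma\times(0,t/2)$ and $\Sigma\times(t/2,t)$. In these slabs they are Poincar\'e dual, up to sign, to the cycles $x\times\{t/4\}$ and $x\times\{3t/4\}$. A primitive of $\beta_0$ is closed on the second slab. So up to sign $\Hel(\beta_0,\tilde\beta_0)$ is the integral of this primitive over the second cycle. By Stokes' theorem this is the integral of $\beta_0$ over a 2-chain in $\R^3$ bounded by the second cycle. That integral is, up to sign, the intersection number of the chain with the first cycle. This proves the claim.

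Finally $|x_i|$ is the absolute value of the integral of $\gamma$ over any of the parallel unit segments that cross the band $R_i$ from one side to the other. Averaging over these segments gives $x_i^2\leq\int_{R_i}|\gamma|^2$. So Lemma \ref{seifert} and \eqref{gamma} imply
$$|\Hel(\beta_0)|\leq4\sqrt N\,\|\gamma\|_{L^2(\Sigma)}^2\leq4t\sqrt N\,\|\beta\|^2.$$
Together with \eqref{error} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=3$]
Suppose first that $M$ is oriented. We take $t=1/\sqrt N$ and apply Lemma \ref{shrink} with $U=H$. The resulting metric $g'$ satisfies
$$\vol(M,g')\geq\vol(H)=\area(Y)\sqrt N,$$
which exceeds $V$ for large $N$. By Lemmas \ref{surface}, \ref{product} and \ref{shrink}(a) we have $Q(M,g')\leq C_0+2$. Therefore
$$P_2(M,g')=P_0(M,g')\leq2C_0+4.$$
By Proposition \ref{slab} and Lemma \ref{shrink}(c) we have $P_1(M,g')\leq11$. The theorem follows from \eqref{hodge}.

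If $M$ is not orientable we use the same construction, and the bounds for the volume, $Q$ and $P_0$ are unchanged. To bound $P_1$ we pass to the orientation cover $\tilde M$. The preimage of $H$ consists of two slabs lying in disjoint balls. A closed 2-form supported in one of the slabs has a primitive supported in the corresponding ball. So the helicity of a form supported in both slabs is the sum of the helicities of its two parts, and Proposition \ref{slab} holds for the preimage of $H$. Hence $P_1(\tilde M,g')\leq11$. Averaging primitives over the deck group shows that $P_1(M,g')\leq11$. By \eqref{hodge} this bounds $\lambda_{1,0}$ and $\lambda_{1,1}$ from below.
\end{proof}

\section{Higher dimensions}

We pass from dimension $n-1$ to dimension $n$ by placing a spherical shell inside $M$.

\begin{proof}[Proof of Theorem \ref{main} for $n\geq4$]
By induction and \eqref{hodge}, the sphere $S=S^{n-1}$ has a metric with $\vol(S)\geq V$, $Q(S)\leq C$ and $P_p(S)\leq C$ for all $p$, where $C$ depends only on $n$. We embed $U=S\times[0,1]$ in a coordinate ball of $M$ and extend the product metric of $U$ to a smooth metric $g$ on $M$.

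Note that $H^p(U;\R)=0$ for $0<p<n/2$. So Lemmas \ref{product} and \ref{shrink} give a metric $g'$ with $\vol(M,g')\geq V$ and
$$Q(M,g')\leq C+2,\qquad P_p(M,g')\leq C+2\quad\text{for }0<p<n/2.$$
By Cheeger's inequality $P_0(M,g')\leq2C+4$. If $M$ is orientable the identity $P_p=P_{n-1-p}$ takes care of $p\geq n/2$, and we conclude by \eqref{hodge}.

If $M$ is not orientable, the Hodge star identifies $P_p$ with the constant $P_{n-1-p}$ for forms with values in the orientation line bundle. This flat bundle is trivial over $U$, so the proof of Lemma \ref{shrink}(b) applies to such forms without change. This bounds $P_p$ for $n/2\leq p\leq n-2$, and hence $\lambda_{1,p}$ for all $p\leq n-2$.
\end{proof}

\section{Spheres easy to cut}

Let $HF_1(\ell)$ be the supremum, over integral 1-cycles in $M$ of length at most $\ell$, of the infimal area of an integral 2-chain bounded by the cycle. Question 4.1 of \cite{PS} asks whether a uniform bound $HF_1(\ell)\leq c\ell^2$ prevents a sequence of 3-spheres from being an expander sequence. We show that a bound on a single value of $HF_1$ is enough.

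The proof follows that of Glynn-Adey and Zhu \cite{GAZ}, who work with the cone over $M$. We replace the cone by a filling of $M$ of small radius, as Nabutovsky and Rotman \cite{NR} do to bound the areas of minimal surfaces.

\begin{Thm}\label{cut}
There is a universal constant $\ell_0$ with the following property. Let $M$ be a closed connected Riemannian 3-manifold of volume 1 with $H_1(M;\Z)=0$, and let $a>HF_1(\ell_0)$. Then some smooth surface of area less than $5a$ separates $M$ into two open sets of volume greater than $1/6$.
\end{Thm}

\begin{proof}
Embed $M$ in $L^\infty(M)$ by $x\mapsto d(x,\cdot)$. By Gromov's filling radius inequality (\cite{Gr}, 1.2.A) there is a universal $R$ such that $M$ is null-homologous in its $R$-neighbourhood. So there are a finite simplicial complex $K$ containing a smooth triangulation of $M$, a map from $K$ to this neighbourhood extending the inclusion of $M$, and a mod 2 simplicial 4-chain $W$ in $K$ with $\bd W=M$.

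After subdividing we may assume that the images of all simplices have diameter less than 1. We may assume also that the edges, triangles and tetrahedra of $M$ have length, area and volume less than $1$, $a$ and $1/5$ respectively. Set $\ell_0=6R+3$.

We define a chain map $\Phi$ from the 3-skeleton of $K$ to mod 2 flat chains in $M$. It is the identity on the simplices of $M$. Any other vertex is sent to a point of $M$ within distance $R$ of its image. Any other edge is sent to a shortest path, which has length at most $2R+1$. The boundary of any other triangle is then sent to a loop of length at most $\ell_0$, and we send the triangle to a filling of area less than $a$.

The boundary of any other tetrahedron is now sent to a 2-cycle of area less than $4a$. As $H_2(M;\Z_2)=0$, this cycle is the boundary of a set of finite perimeter, and also of its complement. We send the tetrahedron to one of these two sets that has volume at most $1/2$.

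Suppose that the images of all tetrahedra have volume less than $1/5$. Then for each 4-simplex $\sigma$ the chain $\Phi(\bd\sigma)$ is a 3-cycle of volume less than 1, so it is zero. Summing over the simplices of $W$ gives $M=\Phi(\bd W)=0$, which is absurd. So there is a set of volume between $1/5$ and $1/2$ with perimeter less than $4a$. We approximate it by a set with smooth boundary.
\end{proof}

\section{Manifolds with continuous profile}

The isoperimetric profile $I_M(v)$ is the infimum of the boundary areas of open sets of volume $v$ with smooth boundary. It can be discontinuous (\cite{NP}, \cite{PS}). Mu\~noz Flores and Nardulli \cite{MN} proved that it is locally H\"older continuous if the Ricci curvature and the volumes of unit balls are bounded below. Question 3 of \cite{NP} asks whether continuity holds without the second assumption.

\begin{Thm}
Let $M^n$ be complete and connected with Ricci curvature bounded below. Then $I_M$ is locally H\"older continuous of exponent $(n-1)/n$ on $(0,\vol(M))$.
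\end{Thm}

\begin{proof}
On a complete manifold the infimum defining $I_M$ does not change if we allow all sets of finite perimeter (see \cite{MN}). Fix $0<a<b<\vol(M)$ and let $\Omega$ be such a set, with volume between $a$ and $b$. It suffices to show that for small $\delta$ we can change the volume of $\Omega$ by $\pm\delta$ while increasing its perimeter by at most $C\delta^{(n-1)/n}$. The constants and the admissible range of $\delta$ may depend on $M$, $a$ and $b$, but not on $\Omega$.

\textit{Adding volume.} Fix a compact set $D$ with $\vol(D)>b$, so that $\vol(D\setminus\Omega)\geq\vol(D)-b>0$. Averaging over centres in the 1-neighbourhood of $D$ shows that for each small $r$ one of these centres $x$ satisfies $\vol(B(x,r)\setminus\Omega)\geq r^n/C$. So there is a ball of radius at most $C\delta^{1/n}$, centred in this neighbourhood, whose union with $\Omega$ has volume exactly $\vol(\Omega)+\delta$. Its boundary has area at most $C\delta^{(n-1)/n}$.

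\textit{Removing volume.} Let $r=\delta^{1/n}$ and cover $M$ by balls $B_i$ of radius $r$ centred at the points of a maximal $r$-separated set. By the Bishop--Gromov inequality $\vol(B_i)\leq C\delta$, and each point lies in at most $k$ of the doubled balls $2B_i$, where $k$ does not depend on $\delta$. Call $B_i$ \textit{good} if
$$\vol(\Omega\cap2B_i)\leq2k\vol(\Omega\cap B_i).$$
Summing the opposite inequality shows that the remaining balls cover at most half of the volume of $\Omega$.

We may therefore pick good balls one at a time until they cover a part of $\Omega$ of volume at least $\delta$. This part has volume at most $C\delta$. Since the balls are good and have bounded overlap, $\sum\vol(\Omega\cap2B_i)\leq C\delta$, where the sum is over the chosen balls. By the co-area formula we may enlarge each chosen ball to a radius between $r$ and $2r$, so that its boundary meets $\Omega$ in area at most $\vol(\Omega\cap2B_i)/r$.

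Removing the enlarged balls increases the perimeter by at most $C\delta/r=C\delta^{(n-1)/n}$. It decreases the volume by an amount between $\delta$ and $C\delta$. We put back the excess by the first step.
\end{proof}

\section{Discussion and further questions}

Theorem \ref{cut} shows that $HF_1(\ell_0)$ tends to infinity for the 3-spheres of Theorem \ref{main}, once they are normalized to have volume 1. So in these spheres loops of bounded length need large fillings, although diffuse cycles have small fillings in the $L^2$ sense. The second property comes from cancellation of signs in the Seifert matrix, which the area of a filling does not detect.

Colin de Verdi\`ere's method allows one to prescribe finitely many eigenvalues on functions, and Guerini \cite{Gu} prescribed the volume together with finitely many eigenvalues on exact forms of degrees $2\leq p\leq n-1$. An upper bound for $\lambda_{1,1}\vol^{2/n}$ would have prevented doing both at once. In view of Theorem \ref{main} one may ask:

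\begin{Qu}
On a closed orientable manifold of dimension $n\geq3$, can one prescribe simultaneously the volume and finitely many simple eigenvalues on coexact $p$-forms for every $0\leq p<n/2$?
\end{Qu}

Our construction gives no control on curvature, and in dimension 3 the known examples of bounded geometry \cite{Zu} have unbounded topology.

\begin{Qu}
Is there an $n$ such that $S^n$ has metrics of uniformly bounded geometry and arbitrarily large volume, with $\lambda_{1,p}$ bounded away from zero for all $p$?
\end{Qu}

Finally, our method does not cover degrees $n-1$ and $n$ on non-orientable manifolds. In our examples the orientation cover contains two large pieces joined only through the shrunken region, which produces a small eigenvalue in these degrees.

\end{document}
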